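# Semisimple symmetric tensor categories beyond moderate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a semisimple symmetric tensor category generated by an object $X$, with $\dim\operatorname{End}(X^{\otimes n})\le (n!)^{2-\varepsilon}$ for some $\varepsilon>0$ and infinitely many $n$. We prove that in characteristic zero $\mathcal C$ admits a tensor functor to a product of $\mathsf{sVec}$ with Deligne's categories $\operatorname{Rep}GL_t$ and $\operatorname{Rep}O_t$, and that in characteristic $2$ it is Tannakian. The exponent $2$ is optimal in both cases. The main step needs no growth assumption: the summands of moderate growth in tensor products are freely generated.

## 1. Introduction

A basic problem of Tannakian theory is to recognize representation categories among symmetric tensor categories. The standard method is to produce a tensor functor to a category that is as simple as possible. The general theorems of this kind assume *moderate growth*: for each object $X$, the length of $X^{\otimes n}$ is at most exponential in $n$.

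**Theorem 1.1.** *Let $\mathcal C$ be a symmetric tensor category of moderate growth over an algebraically closed field $\mathbf k$.*

*(a) (Deligne [De1]) If $\operatorname{char}\mathbf k=0$, then $\mathcal C$ admits a tensor functor to $\mathsf{sVec}$.*

*(b) (Coulembier, Etingof and Ostrik [CEO], extending [O]) If $\operatorname{char}\mathbf k=p$ and $\mathcal C$ is semisimple, then $\mathcal C$ admits a tensor functor to $\mathsf{Ver}_p$. For $p=2$ this target is $\mathsf{Vec}$.*

Part (b) fails without semisimplicity. Benson and Etingof [BE] constructed an infinite chain of counterexamples in characteristic $2$, and asked whether its union is the correct target for finite categories. This led to the conjecture of [BEO] for all categories of moderate growth, whose finite case was recently proved in [CF] and [OAI].

We go in the other direction, keeping semisimplicity and giving up moderate growth. Put
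$$e_n(X)=\dim\operatorname{End}(X^{\otimes n}).$$
In Deligne's categories $\operatorname{Rep}GL_t$ and $\operatorname{Rep}O_t$ [De2], the generator has $e_n=n!$ and $e_n=(2n-1)!!$ respectively. In $\operatorname{Rep}S_t$ it has $e_n=(n!)^{2-o(1)}$, and the theory of oligomorphic groups [HS] gives many more examples of at least this size. One of them, the Delannoy category [HSS], is semisimple in every characteristic. The only general restriction that we know of in this range is that $e_n(X)\ge n!$ whenever $X$ does not have moderate growth ([CEO], Section 4).

**Question 1.2.** Which semisimple categories lie between moderate growth and the growth of $\operatorname{Rep}S_t$? What should replace $\mathsf{sVec}$ as a target for them?

The goal of this paper is to answer this question in characteristics $0$ and $2$. In characteristic zero the targets are products of $\mathsf{sVec}$ with the categories $\operatorname{Rep}GL_t$ and $\operatorname{Rep}O_t$. In characteristic $2$ the whole range is empty. We do not treat odd characteristic or non-semisimple categories.

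The proof has two parts. We first show that the summands of moderate growth in a tensor product are freely generated by "connected" ones. This makes the cumulants of a certain probability distribution nonnegative integers. A theorem of Marcinkiewicz [M] then says that either the distribution is Gaussian or infinitely many cumulants are nonzero. The first case leads to Deligne's categories, and the second to fast growth.

Several ingredients come from earlier work. Adjoining generic vectors is Deligne's method [De1], and Lemma 3.2 follows Snowden's use of odd vectors in [S]. Lemma 3.3 is a multilinear form of the polynomiality criterion of Erman, Sam and Snowden [ESS]. Lemma 3.7 is in the spirit of the results on almost invariant objects in [W] and [KP]. Growth gaps with a similar shape are known for hereditary classes of graphs [BBW].

Section 2 states the main theorem, and Section 3 proves it. Section 4 gives an application to compact groups. Section 5 discusses examples and the sharpness of the hypotheses.

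## 2. The main theorem

Throughout, $\mathbf k$ is algebraically closed of characteristic $0$ or $2$, and $\mathcal C$ is a semisimple symmetric tensor category over $\mathbf k$ in the sense of [EGNO]. Tensor functors are symmetric. We write $\Pi$ for the odd line in $\mathsf{sVec}$.

In characteristic zero, $\operatorname{Rep}GL_t$ is the Karoubian symmetric monoidal category freely generated by a dualizable object of dimension $t$. Similarly, $\operatorname{Rep}O_t$ is freely generated by an object of dimension $t$ with a symmetric self-duality. Their spaces of invariants have bases indexed by perfect matchings. These categories are semisimple for $t\notin\mathbb Z$, and have nonzero negligible morphisms for $t\in\mathbb Z$ ([De2], Sections 9 and 10).

A *standard category* is a product
$$\mathcal D=\mathsf{sVec}\boxtimes\mathcal D_1\boxtimes\dots\boxtimes\mathcal D_r,$$
where each $\mathcal D_i$ is $\operatorname{Rep}GL_{t_i}$ or $\operatorname{Rep}O_{t_i}$, with $t_i\notin\mathbb Z$ and generator $V_i$. An object of $\mathcal D$ is *linear* if it is a direct sum of copies of $\mathbf 1$, $V_i$, $V_i^*$ and their products with $\Pi$.

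**Theorem 2.1.** *Let $\mathcal C$ be generated by an object $X$. Exactly one of the following holds.*

*(i) One has $e_n(X)\le c^n$ for some $c$, and $\mathcal C$ admits a tensor functor to $\mathsf{sVec}$ (to $\mathsf{Vec}$ in characteristic $2$).*

*(ii) The characteristic is zero, one has $n!\le e_n(X)\le c^n\,n!$ for some $c$, and there is a tensor functor from $\mathcal C$ to a standard category that takes $X$ to a linear object.*

*(iii) One has $\displaystyle\liminf_{n\to\infty}\frac{\log e_n(X)}{\log n!}\ge 2$.*

The objects of moderate growth form a tensor subcategory $\mathcal C_{\rm mod}$ (see Lemma 3.4). Let $Y^{\rm mod}$ be the largest subobject of $Y$ that lies in it. Adjunction gives
$$(U\otimes Y)^{\rm mod}=U\otimes Y^{\rm mod}\quad (U\in\mathcal C_{\rm mod}),\qquad (Y^*)^{\rm mod}=(Y^{\rm mod})^*.$$

Let $(Y_i)_{i\in I}$ be a nonempty finite family of objects. For $\varnothing\ne B\subset I$ put $Y_B=\bigotimes_{i\in B}Y_i$, and choose a subobject $P_B$ such that
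$$Y_B^{\rm mod}=P_B\oplus\sum_{\varnothing\ne B'\subsetneq B}Y_{B'}^{\rm mod}\otimes Y_{B\setminus B'}^{\rm mod}.$$
We call $P_B$ the *connected part* of $Y_B$. Being isomorphic to the quotient by the displayed sum, it is additive in each $Y_i$.

**Theorem 2.2.** *With no assumption on growth, the natural morphism*
$$\bigoplus_{\pi}\ \bigotimes_{B\in\pi}P_B\longrightarrow Y_I^{\rm mod}$$
*is an isomorphism, where $\pi$ runs over the set partitions of $I$.*

For instance, if $\mathcal C_{\rm mod}=\mathsf{Vec}$, then products of connected invariants form a basis of $\operatorname{Hom}(\mathbf 1,Y_I)$.

Both theorems are proved in the next section. The first yields an intrinsic characterization of Deligne's categories. We write $\operatorname{Rep}Sp_t$ for the subcategory of $\mathsf{sVec}\boxtimes\operatorname{Rep}O_{-t}$ generated by $\Pi$ times the generator.

**Corollary 2.3.** *Let $\mathcal C$ be generated by a simple object $X\not\cong\mathbf 1$. Suppose that $\mathcal C_{\rm mod}=\mathsf{Vec}$, and that $e_n(X)\le(n!)^{2-\varepsilon}$ for some $\varepsilon>0$ and infinitely many $n$. Then $\operatorname{char}\mathbf k=0$, and $\mathcal C$ is equivalent to $\operatorname{Rep}GL_t$, $\operatorname{Rep}O_t$ or $\operatorname{Rep}Sp_t$ for some $t\notin\mathbb Z$.*

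*Proof.* We are in case (ii). Since $\mathcal C_{\rm mod}=\mathsf{Vec}$, formula (3.3) below shows that the functor is fully faithful. So it takes $X$ to a simple linear object, which is neither $\mathbf 1$ nor $\Pi$. ∎

## 3. Proof of the main theorem

In Subsections 3.1–3.5 we prove Theorem 2.2. In characteristic zero we may replace $\mathcal C$ by $\mathcal C\boxtimes\mathsf{sVec}$ for this purpose, and we do so. In characteristic $2$, all references to $\Pi$ and to odd vectors are to be omitted. Signs follow the usual rule and play no role.

### 3.1. Generic vectors

Let $\Omega$ be a countably infinite set and $\Gamma$ its group of permutations. For a finite subset $S\subset\Omega$, let $\Gamma_S$ be its pointwise stabilizer. Consider the commutative ind-algebra
$$R=\operatorname{Sym}\Big(\bigoplus_{\omega\in\Omega}\bigoplus_{L}L^*\Big),$$
where $L$ runs over the simple objects up to isomorphism. Let $R_S$ be the subalgebra generated by the summands with $\omega\in S$. Each pair $(\omega,L)$ gives a morphism $\mathbf 1\to L\otimes R$, which we call the *generic vector* of $L$ at $\omega$.

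A morphism $f\colon Y\to Z\otimes R$ is the same as a morphism of free $R$-modules, so such morphisms can be composed and tensored. It is also the same as a morphism $Y\otimes Z^*\to R$. The images in $R$ multiply under tensor product. Let $\mathcal N\subset R$ be the sum of the nilpotent subobjects of finite length. It is an ideal, and $f$ vanishes modulo $\mathcal N$ if and only if $f^{\otimes n}=0$ for some $n$.

**Lemma 3.1.** *The product of two nonzero subobjects of $R/\mathcal N$ is nonzero. In characteristic $2$ one has $\mathcal N=0$.*

*Proof.* Let $Z,Z'\subset R_S$ have finite length and not be nilpotent. Choose $\sigma\in\Gamma$ with $\sigma S\cap S=\varnothing$. Then $(Z\cdot\sigma Z')^n\cong Z^n\otimes Z'^n\neq0$ for all $n$.

Let $\mathfrak p$ be maximal among the ideals containing no power of $Z\cdot\sigma Z'$. As for ordinary rings, products of nonzero subobjects of $R/\mathfrak p$ are nonzero. Taking leading coefficients shows the same for $(R/\mathfrak p)[s]$. Consider the homomorphism $R_S\to(R/\mathfrak p)[s]$ given on generators by $(1-s)\operatorname{id}+s\sigma$. It is nonzero on $Z$ (set $s=0$) and on $Z'$ (set $s=1$). Hence it is nonzero on every power of $ZZ'$, which proves the first claim.

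Now let the characteristic be $2$, and write $R=\operatorname{Sym}W$. Let $Y^{(1)}=\operatorname{Ker}(1+s)/\operatorname{Im}(1+s)$ be the Frobenius twist, where $s$ is now the symmetry of $Y\otimes Y$. This is an additive symmetric monoidal functor, and it is exact and faithful because $\mathcal C$ is semisimple. Multiplication induces a homomorphism
$$\phi\colon R^{(1)}=\operatorname{Sym}(W^{(1)})\to R,$$
which kills $Z^{(1)}$ whenever $Z^2=0$. So it suffices to show that $\phi$ is injective.

Identify $W^{(1)}$ with a complement to $\operatorname{Im}(1+s)$ in $\operatorname{Ker}(1+s)$. Then $W^{(1)}\to\operatorname{Sym}^2W$ is a split injection. Compose $\phi\colon\operatorname{Sym}^nW^{(1)}\to\operatorname{Sym}^{2n}W$ with the transfer
$$\operatorname{Sym}^{2n}W\to\operatorname{Sym}^n(\operatorname{Sym}^2W),$$
which is a sum over the perfect matchings of $2n$ points. The group $(\mathbb Z/2)^n$ generated by the transpositions $(2i-1,2i)$ acts trivially on $(W^{(1)})^{\otimes n}$. Hence matchings in the same orbit of this group contribute equally. The only orbit of odd size is the standard matching. So the composite is $\operatorname{Sym}^n$ of a split injection, and is injective. ∎

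Thus $A_0=\operatorname{Hom}(\mathbf 1,R/\mathcal N)$ is a domain. Let $K$ be its fraction field, and put $\mathcal O=(R/\mathcal N)\otimes_{A_0}K$. This algebra contains $R/\mathcal N$. Let $\mathcal C_K$ be the rigid symmetric monoidal category with the objects of $\mathcal C$ and morphisms $\operatorname{Hom}(Y,Z\otimes\mathcal O)$. Define a super vector space over $K$ by
$$M(Y)=\operatorname{Hom}_{\mathcal C_K}(\mathbf 1,Y)\oplus\operatorname{Hom}_{\mathcal C_K}(\Pi,Y).$$

The functor $M$ is exact on $\mathcal C$, extends to ind-objects, and comes with products $M(Y)\otimes_KM(Z)\to M(Y\otimes Z)$. One has $M(\mathbf 1)=K$, since a copy of $\Pi$ in a commutative algebra has square zero. The group $\Gamma$ acts semilinearly on $M(Y)$, compatibly with products and with the morphisms of $\mathcal C$. Every vector is fixed by some $\Gamma_S$.

**Lemma 3.2.** *A nonzero morphism $f\colon Y\to Z$ in $\mathcal C_K$ is nonzero on $M(Y)$.*

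*Proof.* We may assume that $Y$ is simple and that $f$ is represented by a non-nilpotent morphism over $R_S$. Let $y$ be the generic vector of $Y$ at a point outside $S$. Then $fy\neq0$ over $R$, which settles characteristic $2$.

In characteristic zero, $(fy)^{\otimes n}=0$ if and only if $f^{\otimes n}$ is killed by the symmetrizer in $\mathbf kS_n$. The generic vector of $\Pi\otimes Y$ similarly detects the antisymmetrizer. Suppose that both kill $f^{\otimes n}$. The annihilator of $f^{\otimes n^2}$ in $\mathbf kS_{n^2}$ is a two-sided ideal containing both. It is the unit ideal, since a partition of $n^2$ has a row or a column of length at least $n$. This contradicts the choice of $f$. ∎

In particular, $M$ is faithful and the pairing $M(Y^*)\times M(Y)\to K$ is nondegenerate. By duality and induction, a nonzero morphism $Y_1\otimes\dots\otimes Y_d\to Z$ in $\mathcal C_K$ is nonzero on some product of vectors.

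### 3.2. A monomial basis

Let $D_B\subset M(Y_B)$ be the span of the products $M(Y_{B'})\cdot M(Y_{B\setminus B'})$ with $\varnothing\ne B'\subsetneq B$, and put $Q_B=M(Y_B)/D_B$. For each nonempty $B\subset I$, choose homogeneous elements of $M(Y_B)$ lifting a basis of $Q_B$. We call them the *generators on $B$*. A *monomial on $I$* is a product of generators on the blocks of a partition of $I$.

**Lemma 3.3.** *The monomials on $I$ form a basis of $M(Y_I)$. In particular, $M(Y)\otimes_KM(Z)\to M(Y\otimes Z)$ is injective.*

*Proof.* We use induction on $|I|$. It is clear that the monomials span. Suppose there is a nontrivial relation. Let $x$ be a generator occurring in it whose block $B$ has maximal size. We have $B\ne I$, since the generators on $I$ are independent modulo $D_I$.

Write the relation as $xg+r=0$, where no monomial of $r$ involves $x$. By induction, $g\in M(Y_{I\setminus B})$ is nonzero. Pick $i\notin B$. By Lemma 3.2, there is a homogeneous $\xi\in M(Y_i^*)$ such that the contraction $\iota_\xi g$ is nonzero. Then
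$$\pm x\cdot\iota_\xi g+\iota_\xi r=0.$$
Expand this in the monomial basis on $I\setminus\{i\}$. The first term is a nonzero combination of monomials involving $x$. In the second term, contraction replaces one generator by products of generators on blocks of size less than $|B|$. So $x$ does not occur there, a contradiction. ∎

### 3.3. Objects of moderate growth

**Lemma 3.4.** *The following are equivalent:*

*(a) $Y$ has moderate growth;*

*(b) $\mathbf kS_n\to\operatorname{End}(Y^{\otimes n})$ is not injective for some $n$;*

*(c) $M(Y)$ is finite dimensional.*

*In this case $Y$ is isomorphic in $\mathcal C_K$ to a sum of copies of $\mathbf 1$ and $\Pi$, and $M(Y\otimes Z)=M(Y)\otimes_KM(Z)$ for all $Z$.*

*Proof.* Counting dimensions shows that (a) implies (b). By nondegeneracy of the pairing, every finite dimensional graded subspace $U\subset M(Y)$ splits off from $Y$ in $\mathcal C_K$. If $\dim U\ge2n$, then $\mathbf kS_n$ acts faithfully on $U^{\otimes n}$. So (b) implies (c).

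If (c) holds, take $U=M(Y)$. The complementary idempotent kills $M(Y)$, so it vanishes by Lemma 3.2. This proves the last assertions. It also bounds the length of $Y^{\otimes n}$ by $(\dim M(Y))^n$, giving (a). ∎

The next lemma needs some care, because a tensor product of reduced algebras in $\mathcal C$ may have nilpotent ideals.

**Lemma 3.5.** *Every finite dimensional $\Gamma$-stable subspace $U\subset M(Y)$ lies in $M(Y^{\rm mod})$.*

*Proof.* After projecting to a summand and possibly tensoring with $\Pi$, we may assume that $Y$ is simple and that $U$ is nonzero and even. We must show that $Y$ has moderate growth.

Let $\mathcal O_S$ be the image of $R_S$ in $\mathcal O$. For large $S$, there is a basis $y_1,\dots,y_a$ of $U$ consisting of morphisms $\mathbf 1\to Y\otimes\mathcal O_S$. Put $W=Y^{\otimes a}$ and
$$w=\sum_{\sigma\in S_a}\operatorname{sgn}(\sigma)\,y_{\sigma(1)}\otimes\dots\otimes y_{\sigma(a)}\colon\ \mathbf 1\to W\otimes\mathcal O_S .$$
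Let $w'$ be a translate of $w$ defined over a set disjoint from $S$. Since $U$ is stable, $w$ and $w'$ are proportional in $M(W)$. Therefore
$$\delta=w\otimes w'-w'\otimes w$$
is nilpotent as a morphism over $\mathcal O_S\otimes\mathcal O_S$. Let $N\ge1$ be minimal such that $\delta^{\otimes N}=0$ over this algebra.

Consider the supercommutative $K$-algebra $\Lambda=M(\mathcal O_S)$. The inclusion $\mathcal O_S\subset\mathcal O$ gives a homomorphism $\operatorname{ev}\colon\Lambda\to K$. For $\alpha\in M(W^*)$, let $\langle\alpha\rangle\in\Lambda$ be its image under $w\colon W^*\to\mathcal O_S$. Then $\operatorname{ev}\langle\alpha\rangle=\alpha(w)$. Define $\langle\xi,y_j\rangle\in\Lambda$ for $\xi\in M(Y^*)$ in the same way. Choose even $\xi_1,\dots,\xi_a\in M(Y^*)$ dual to the $y_j$, and put
$$f=\langle\xi_1\otimes\dots\otimes\xi_a\rangle=\det\big(\langle\xi_i,y_j\rangle\big),\qquad H=\{\langle\alpha\rangle:\alpha(w)=0\}.$$
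Then $\operatorname{ev}f=1$, and every $\langle\alpha\rangle$ lies in $Kf+H$.

By Lemma 3.3, the equation $\delta^{\otimes N}=0$ gives
$$\prod_{i=1}^N(f\otimes h_i-h_i\otimes f)=0\ \text{ in }\Lambda\otimes_K\Lambda\qquad(h_i\in H).\tag{3.1}$$
Applying $\operatorname{ev}\otimes1$, we get $H^N=0$.

We claim that $H^{N-1}\ne0$. Embed the first copy of $\mathcal O_S$ in $\mathcal O$. Then $\delta^{\otimes(N-1)}$ becomes a nonzero morphism $(W^*\otimes W^*)^{\otimes(N-1)}\to\mathcal O_S$ over $\mathcal O$. By Lemma 3.2 it is nonzero on a product of vectors. Its value there is a product of $N-1$ elements of the form $\alpha(w)\langle\beta\rangle\mp\beta(w)\langle\alpha\rangle$, and these lie in $H$.

Next, $f$ is not a zero divisor. Indeed, if $fg=0$ then $(Kf+H)^Ng=0$, so $w^{\otimes N}g=0$ by Lemma 3.2. But multiplication by $w^{\otimes N}$ is an injective morphism $\mathcal O_S\to W^{\otimes N}\otimes\mathcal O_S$ by Lemma 3.1. Hence $g=0$.

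Choose homogeneous $\theta_1,\dots,\theta_{N-1}\in f^{-1}H\subset\Lambda[f^{-1}]$ with nonzero product. They are nilpotent, so they generate a finite dimensional local algebra $\Lambda'$. For any homogeneous $\theta\in f^{-1}H$, equation (3.1) gives
$$(\theta\otimes1-1\otimes\theta)\prod_{i=1}^{N-1}(\theta_i\otimes1-1\otimes\theta_i)=0.$$
Apply to the second factor a homogeneous linear functional with value $1$ on $\theta_1\cdots\theta_{N-1}$. We obtain $\theta b\in\Lambda'$, where $b\in\Lambda'$ has constant term $\pm1$ and so is a unit. Thus $f^{-1}H\subset\Lambda'$, and $H$ is finite dimensional.

Finally, Cramer's rule gives
$$f\cdot\langle\xi,y_1\rangle\in\sum_{i=1}^a(Kf+H)\langle\xi_i,y_1\rangle\qquad\text{for all }\xi\in M(Y^*).$$
The right side is finite dimensional. The left side is injective in $\xi$, because $Y$ is simple and so $y_1\colon Y^*\to\mathcal O_S$ is injective. Hence $M(Y^*)$ is finite dimensional, and Lemma 3.4 applies. ∎

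### 3.4. Semilinear representations

By a *$\Gamma$-module* we mean a $K$-vector space with a semilinear action of $\Gamma$, in which each vector is fixed by some $\Gamma_S$. We call it *anisotropic* if it has no nonzero finite dimensional submodule.

The *left support* of $c\in E_1\otimes E_2$ is the smallest subspace $L\subset E_1$ with $c\in L\otimes E_2$. The right support is defined similarly. Taking left supports shows that $E_1\otimes E_2$ is anisotropic whenever $E_1$ is.

**Lemma 3.6.** *Let $E$ be anisotropic. Let $U,U'\subset E$ be finite dimensional subspaces, stable under $\Gamma_S$ and $\Gamma_{S'}$ respectively. If $S\cap S'=\varnothing$, then $U\cap U'=0$.*

*Proof.* Assume the contrary. Then $U_0=\sum_{g\in\Gamma_S}(U\cap gU')$ is nonzero, finite dimensional and $\Gamma_S$-stable. It lies in a finite sum $U''=\sum_j g_jU'$ with $g_j\in\Gamma_S$. This sum is stable under $\Gamma_{S''}$, where $S''=\bigcup_j g_jS'$ is disjoint from $S$.

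For finite $T\subset\Omega$, let $E_T$ be the sum of the spaces $hU_0$ with $hS\cap T=\varnothing$. Since $hU_0$ depends only on $h|_S$, we have $E_{S''}\subset U''$. The spaces $E_T$ are nonzero, they decrease with $T$, and $gE_T=E_{gT}$. If $E_T$ has minimal dimension, then $E_T=E_{T\cup gT}=gE_T$ for all $g$. This contradicts anisotropy. ∎

**Lemma 3.7.** *If $E_1,E_2$ are anisotropic and $N$ is finite dimensional, then every exact sequence of $\Gamma$-modules*
$$0\to E_1\otimes E_2\to E\to N\to0$$
*splits.*

*Proof.* Tensor with $N^*$ and pull back along $K\to N^*\otimes N$. This reduces us to $N=K$, and we must find an invariant lift of $1$.

Take any lift $x$, fixed by $\Gamma_S$. For an injection $i\colon S\to\Omega$, let $x_i$ be the corresponding translate of $x$. Let $L_{ij}$ and $L'_{ij}$ be the left and right supports of $x_i-x_j$. Consider the affine subspaces
$$\mathbb A_{ij}=x_i+L_{ij}\otimes E_2.$$

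Let $i,i',j,j'$ have pairwise disjoint images, and put $L=L_{ii'}+L_{jj'}$. The elements $x_i-x_j$ and $x_{i'}-x_{j'}$ have the same image in $(E_1/L)\otimes E_2$. The right support of this image lies in $L'_{ij}\cap L'_{i'j'}$, which is zero by Lemma 3.6. So $x_i-x_j\in L\otimes E_2$, that is, $\mathbb A_{ii'}$ meets $\mathbb A_{jj'}$. They meet in a single point, since $L_{ii'}\cap L_{jj'}=0$.

Now take three mutually disjoint pairs. By Lemma 3.6, the sum of their three left supports is direct. The cyclic differences of the three intersection points sum to zero, and lie in the three corresponding summands. So the three points coincide.

Any two choices of disjoint pairs can be compared by means of further pairs disjoint from both. Hence the intersection point is independent of all choices, and so is $\Gamma$-invariant. ∎

### 3.5. Proof of Theorem 2.2

We prove the following statements by induction on $|I|$:

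(a) the map $M(P_I)\to Q_I$ is injective;

(b) its cokernel $\overline Q_I$ is anisotropic.

Put
$$J=\sum_{\varnothing\ne B\subsetneq I}Y_B^{\rm mod}\otimes Y_{I\setminus B}\subset Y_I .$$
By exactness of $M$ and Lemma 3.4,
$$M(J)=\sum_B M(Y_B^{\rm mod})\cdot M(Y_{I\setminus B})\subset D_I.$$

By (a) for the proper subsets $B$, we may choose the generators on $B$ so that they include a basis of $M(P_B)$. Then $M(J)$ is spanned by the monomials that have at least two factors, one of which lies in some $M(P_B)$.

Filter $\overline D=D_I/M(J)$ by the number of factors. This filtration is $\Gamma$-stable, and by Lemma 3.3 its layers are
$$\bigoplus_{|\pi|=m}\ \bigotimes_{B\in\pi}\overline Q_B,\qquad m\ge2.$$
By (b) for the proper subsets, each summand here is a tensor product of two anisotropic modules. Hence $\overline D$ is anisotropic. Applying Lemma 3.7 to one layer at a time, we also see that every extension of a finite dimensional $\Gamma$-module by $\overline D$ splits.

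The module $M(P_I)\cap D_I$ is finite dimensional, so its image in $\overline D$ is zero. It therefore lies in $M(P_I\cap J)$. But
$$J^{\rm mod}=\sum_BY_B^{\rm mod}\otimes Y_{I\setminus B}^{\rm mod},$$
so $P_I\cap J=0$. This proves (a).

A finite dimensional submodule of $\overline Q_I$ has a finite dimensional preimage $N$ in $Q_I=M(Y_I/J)/\overline D$. By the splitting property, $N$ lifts to a submodule of $M(Y_I/J)$. By Lemma 3.5, the lift lies in $M((Y_I/J)^{\rm mod})$, which is the image of $M(P_I)$. This proves (b).

By (a) and Lemma 3.3, the morphism in Theorem 2.2 becomes injective after applying $M$. So it is injective. It is surjective by the definition of the $P_B$. ∎

### 3.6. Cumulants

We return to the original category $\mathcal C$, generated by $X$. Fix a fiber functor $F$ on $\mathcal C_{\rm mod}$, as provided by Theorem 1.1. For $U\in\mathcal C_{\rm mod}$, let $d(U)$ be the total dimension of $F(U)$. Put $\tau(Y)=d(Y^{\rm mod})$, and extend $d$ and $\tau$ linearly to the real Grothendieck rings.

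**Lemma 3.8.** *One has $\tau(x^*x)\ge0$ for all $x\in\operatorname{Gr}(\mathcal C)\otimes\mathbb R$.*

*Proof.* Give $\operatorname{Gr}(\mathcal C)\otimes\mathbb R$ the inner product for which the simple objects are orthonormal. Let $\mathcal H$ be the completion of $\operatorname{Gr}(\mathcal C_{\rm mod})\otimes\mathbb R$. An object $U\in\mathcal C_{\rm mod}$ acts on $\mathcal H$ with norm at most $d(U)$, by Schur's test with the weights $d(L)$.

Put $a=(x^*x)^{\rm mod}$. For $b\in\operatorname{Gr}(\mathcal C_{\rm mod})\otimes\mathbb R$ we have $\langle ab,b\rangle=\langle xb,xb\rangle\ge0$. So $a$ is a positive operator on $\mathcal H$, and we must show that $d(a)\ge0$.

Let $U\in\mathcal C_{\rm mod}$ be a nonzero self-dual object containing every simple object that occurs in $a$. Let $L$ run over the distinct simple summands of $U^{\otimes n}$. Tracing out the multiplicity spaces gives an $S_n$-invariant surjection $(U\otimes U^*)^{\otimes n}\to\bigoplus_L L\otimes L^*$. Hence
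$$\sum_L d(L)^2\le d(\operatorname{Sym}^n(U\otimes U^*)),$$
and the right side is polynomially bounded in $n$. By the Cauchy–Schwarz inequality,
$$d(U)^{2n}\le e_n(U)\sum_L d(L)^2\le\|U\|^{2n}\sum_L d(L)^2 .$$
Therefore $\|U\|=d(U)$.

Since $U$ acts by a symmetric matrix with nonnegative entries, there are unit vectors $v_n$ with $\langle Uv_n,v_n\rangle\to d(U)$. Each simple $L\subset U$ satisfies $\langle Lv_n,v_n\rangle\le d(L)$, so each of these terms tends to $d(L)$. It follows that $d(a)=\lim\langle av_n,v_n\rangle\ge0$. ∎

Put $Z=X\oplus X^*$, and let $P_n$ be the connected part of $Z^{\otimes n}$.

**Proposition 3.9.** *Either $P_n=0$ for all $n\ge3$, or $P_n\ne0$ for infinitely many $n$.*

*Proof.* Put $m_n=\tau(Z^{\otimes n})$ and $\kappa_n=d(P_n)$. Theorem 2.2 gives
$$\sum_{n\ge0}m_n\frac{z^n}{n!}=\exp q(z),\qquad q(z)=\sum_{n\ge1}\kappa_n\frac{z^n}{n!}.$$
By Lemma 3.8, the matrix $(m_{i+j})$ is positive semidefinite. By Hamburger's theorem, the $m_n$ are therefore the moments of a probability measure $\mu$ on $\mathbb R$.

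It remains to apply the theorem of Marcinkiewicz, whose proof is short in this case. Suppose that $q$ is a polynomial of degree $\ell\ge3$. Then $\int e^{zx}d\mu=\exp q(z)$ for all $z\in\mathbb C$, so $\operatorname{Re}q(z)\le q(\operatorname{Re}z)$. This fails for $z=\rho e^{2\pi i/\ell}$ and large $\rho$, because $\kappa_\ell>0$ and $|\cos(2\pi/\ell)|<1$. ∎

### 3.7. Proof of (iii) when infinitely many $P_n$ are nonzero

Let $P_\ell\ne0$. Consider in Theorem 2.2 the partitions of $\ell m$ points into blocks of size $\ell$. They show that $Z^{\otimes\ell m}$ contains $(\ell m)!/(\ell!^m\,m!)$ copies of $P_\ell^{\otimes m}$. So
$$e_{\ell m}(Z)\ge\Big(\frac{(\ell m)!}{\ell!^m\,m!}\Big)^2 .$$

On the other hand, $Z^{\otimes n}$ is a sum of $2^n$ objects, each with endomorphism algebra of dimension $e_n(X)$. By semisimplicity and the Cauchy–Schwarz inequality, $e_n(Z)\le4^ne_n(X)$. Since $e_n(X)$ is nondecreasing, we obtain
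$$\liminf_{n\to\infty}\frac{\log e_n(X)}{\log n!}\ge2\Big(1-\frac1\ell\Big).$$
As $\ell$ can be arbitrarily large, (iii) holds.

### 3.8. Proof of (i) and (ii) in the remaining case

Assume that $P_n=0$ for $n\ge3$. Write $Z=Z^{\rm mod}\oplus V$. If $V=0$, then (i) holds by Theorem 1.1, so assume that $V\neq0$.

The object $V$ is self-dual and $V^{\rm mod}=0$. By additivity of connected parts, Theorem 2.2 becomes
$$(V^{\otimes n})^{\rm mod}=\bigoplus_{\text{perfect matchings}}\ \bigotimes_{\text{pairs}}(V\otimes V)^{\rm mod}.\tag{3.2}$$
Let $A=(V\otimes V^*)^{\rm mod}$, which is a nonzero algebra in $\mathcal C_{\rm mod}$.

**Lemma 3.10.** *The superalgebra $F(A)$ is semisimple, and $\operatorname{char}\mathbf k=0$.*

*Proof.* Put $W=V\otimes V$ and $E=(W\otimes W^*)^{\rm mod}$. For $U,U'\in\mathcal C_{\rm mod}$ we have
$$\operatorname{Hom}_E(U\otimes E,U'\otimes E)=\operatorname{Hom}_{\mathcal C}(U\otimes W,U'\otimes W).$$
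Since $\mathcal C$ is semisimple, the cokernel of a morphism between free $E$-modules is a direct summand of its target. So the category of $E$-modules in $\mathcal C_{\rm mod}$ is semisimple.

By (3.2), $E$ is a sum of three terms. One of them is the ideal $W^{\rm mod}\otimes(W^*)^{\rm mod}$, and the quotient by it is
$$\overline E=(A\otimes A)\rtimes S_2.$$
Hence every $\overline E$-module is projective. The algebra $\overline E$ is free over $A\otimes A$, and every $A\otimes A$-module is a summand of the restriction of its induced module. So every $A\otimes A$-module is projective.

Self-duality of $V$ gives $A\cong A^{\rm op}$. It follows that $A$ is projective as a bimodule. Thus $F(A)$ is separable, and hence semisimple.

Suppose that the characteristic is $2$. Then $\mathcal C_{\rm mod}=\operatorname{Rep}G$ for an affine group scheme $G$, and $F(A)$ is a product of matrix algebras. For a primitive idempotent $e\in F(A)$ we have
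$$(e\otimes e)F(\overline E)(e\otimes e)=\mathbf kS_2.$$
So the radical of $F(\overline E)$ is nonzero. The group scheme $G$ acts on $F(\overline E)$ through $\operatorname{Aut}F(A)$, which is smooth and therefore preserves the radical. Thus $\overline E$ has a nonzero nilpotent ideal in $\mathcal C_{\rm mod}$. This contradicts the semisimplicity of its module category. ∎

We now construct the functor in (ii). Extend $F$ to $\mathcal C_{\rm mod}\boxtimes\mathsf{sVec}$. Let $\mathcal C'$ be the Karoubian envelope of the category with the objects of $\mathcal C\boxtimes\mathsf{sVec}$ and morphisms
$$\operatorname{Hom}_{\mathcal C'}(Y,Y')=F\big((Y'\otimes Y^*)^{\rm mod}\big)_{\rm even}.\tag{3.3}$$
The functor $Y\mapsto F(Y^{\rm mod})$ is lax symmetric monoidal. So $\mathcal C'$ is a rigid symmetric monoidal category, and there is a faithful symmetric monoidal functor $\mathcal C\to\mathcal C'$.

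Two properties of $\mathcal C'$ follow from the formulas for $(U\otimes Y)^{\rm mod}$ and $(Y^*)^{\rm mod}$ in Section 2. First, every object of $\mathcal C_{\rm mod}$ becomes a sum of copies of $\mathbf 1$ and $\Pi$, by Yoneda's lemma. Second, the trace pairings are perfect, so $\mathcal C'$ has no nonzero negligible morphisms.

By Lemma 3.10, in $\mathcal C'$ the object $V$ is a sum of copies of objects $V_i$ and $\Pi V_i$, where $\operatorname{End}(V_i)=\mathbf k$ and there are no nonzero morphisms from $V_i$ to $V_j$ or $\Pi V_j$ for $i\ne j$. The endomorphism superalgebra of each $V_i$ is a division superalgebra.

The dimension $t_i$ of $V_i$ is nonzero, since its identity is not negligible. So $\Pi V_i$, whose dimension is $-t_i$, is isomorphic to neither $V_i$ nor $V_i^*$. In particular, $V_i$ has no nonzero odd endomorphisms.

Since $V$ is self-dual, we may tensor some of the $V_i$ with $\Pi$ so that each of them is of one of two kinds. Either it is dual to some $V_j$ with $j\neq i$, or it has a symmetric self-duality.

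The universal properties now give a symmetric monoidal functor
$$\mathcal D=\mathsf{sVec}\boxtimes\mathcal D_1\boxtimes\dots\boxtimes\mathcal D_r\longrightarrow\mathcal C'.$$
There is a factor $\operatorname{Rep}GL_{t_i}$ for each dual pair, and a factor $\operatorname{Rep}O_{t_i}$ for each self-dual $V_i$.

Apply $F$ to (3.2) and cut down by the idempotents defining the $V_i$. We find that the invariants in a tensor product of the $V_i$ have a basis indexed by the perfect matchings that pair each factor with a dual one, and that there are no odd invariants. The same holds in $\mathcal D$, so the functor is fully faithful. It is essentially surjective because $Z$ generates $\mathcal C$. Finally, $t_i\notin\mathbb Z$ because $\mathcal C'$ has no nonzero negligible morphisms.

Thus $\mathcal C'$ is a standard category, and $\mathcal C\to\mathcal C'$ is a tensor functor. It takes $Z$, and hence $X$, to a linear object. If the image of $X$ has $s$ simple summands, then
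$$e_n(X)\le s^{2n}(2n-1)!!\le(2s^2)^n\,n!.$$
Lemma 3.4 gives $e_n(X)\ge n!$, since $X$ does not have moderate growth. So (ii) holds.

The three growth conditions are mutually exclusive, and Theorem 2.1 is proved. ∎

### 3.9. Remarks

**Remark 3.11.** Write $\mathcal C_{\rm mod}=\operatorname{Rep}(G,z)$ for an affine supergroup $G$. By (3.3), the morphisms of $\mathcal C$ in case (ii) are recovered from those of the standard category by taking $G$-invariants.

**Remark 3.12.** Semisimplification [EO] does not increase the numbers $e_n(X)$. So if an object of an arbitrary symmetric tensor category over $\mathbf k$ violates (iii), its image in the semisimplification generates a category of type (i) or (ii).

## 4. Connection with characters of compact groups

The trace of a large random unitary or orthogonal matrix is asymptotically Gaussian [DS], whereas the trace of a large random permutation matrix is asymptotically Poisson. In both cases the limiting cumulants are nonnegative integers. Our results show that this is a general phenomenon.

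**Corollary 4.1.** *Let $V_j$ be complex representations of compact groups $G_j$, with characters $\chi_j$. Suppose that for all $a,b\ge0$:*

*(a) the moments $\int_{G_j}\chi_j^a\,\overline\chi_j^{\,b}$ converge to a finite limit $m_{a,b}$;*

*(b) the least dimension of a nontrivial irreducible constituent of $V_j^{\otimes a}\otimes V_j^{*\otimes b}$ tends to infinity.*

*Then all joint cumulants of the moments $m_{a,b}$ are nonnegative integers. Moreover, either those of order at least $3$ vanish, so that the limit is Gaussian, or $m_{n,n}\ge(n!)^{2-o(1)}$.*

*Proof.* In a nonprincipal ultraproduct of the categories $\operatorname{Rep}G_j$, let $\mathcal C$ be the Karoubian rigid monoidal subcategory generated by $X=(V_j)$. By (a), its endomorphism algebras are finite dimensional and semisimple. So it is a semisimple symmetric tensor category over the ultrapower of $\mathbb C$, and $e_n(X)=m_{n,n}$.

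By (b), each group algebra of $S_n$ acts faithfully on the $n$-th tensor power of any nontrivial simple object. Hence $\mathcal C_{\rm mod}=\mathsf{Vec}$ by Lemma 3.4. Theorem 2.2 identifies the cumulants with the dimensions of the connected parts of tensor products of $X$ and $X^*$. The last assertion follows from Proposition 3.9 and Subsection 3.7. ∎

The proof does not use the classification of finite simple groups, in contrast with the results of [GT] on groups with small moments.

## 5. Examples

### 5.1. The categories $\operatorname{Rep}O_t$ and $\operatorname{Rep}S_t$

Let $t$ be transcendental, so that $\mathcal C_{\rm mod}=\mathsf{Vec}$ in both cases. For the generator of $\operatorname{Rep}O_t$, the only nonzero connected part is $\mathbf 1$ in degree $2$. For the generator of $\operatorname{Rep}S_t$, the connected part is $\mathbf 1$ in every degree. Theorem 2.2 recovers the bases of invariants indexed by perfect matchings and by set partitions.

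In the second example $e_n$ is the number of partitions of a set of size $2n$, which is $(n!)^{2-o(1)}$. So the exponent in Theorem 2.1(iii) is optimal in characteristic zero.

### 5.2. The Delannoy category

This category is semisimple over every field [HSS]. For its generator, $e_n$ is the number of weak orderings of $2n$ points, which lies between $(2n)!$ and $4^n(2n)!$. So the exponent is also optimal in characteristic $2$.

### 5.3. The remaining cases

Semisimplicity cannot be dropped in characteristic $2$. The categories of [BE] other than $\mathsf{Vec}$ have moderate growth and are not Tannakian. Also, the tautological object in an ultraproduct of the categories $\operatorname{Rep}GL_N$ has $e_n=n!$.

In odd characteristic our argument breaks down at Lemma 3.2. We leave the following open.

**Question 5.1.** Let $\mathcal C$ be a semisimple symmetric tensor category in odd characteristic $p$, generated by an object $X$ with $e_n(X)\le(n!)^{2-\varepsilon}$ for all large $n$. Must $\mathcal C$ admit a tensor functor to $\mathsf{Ver}_p$?
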